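\documentclass[11pt]{article}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\dd}{\mathrm d}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\ord}{\operatorname{ord}}

\title{Compactifications of affine space in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a smooth complete variety over an algebraically closed field, and let $Y\subset X$ be a prime divisor with $X\setminus Y\cong\A^n$. We prove that if $Y$ is smooth, then $X$ is $\PP^n$ and $Y$ is a hyperplane. This establishes the algebraic form of the conjecture of Van de Ven and Brenton--Morrow in every characteristic; the complex case is a theorem of Li--Zhou. When $Y$ is singular, we bound the dimension of its singular locus from below in terms of the index of $X$. The proof uses the compactly supported \'etale cohomology of spaces of Laurent series, and requires neither a lifting to characteristic zero nor resolution of singularities.
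\end{abstract}

\section{Introduction}\label{sec:intro}

Affine space has many smooth compactifications, even with irreducible boundary; quadrics and Grassmannians are familiar examples. Their classification over $\C$ is Problem~27 in Hirzebruch's list \cite{Hir}. A conjecture going back to Van de Ven \cite{VdV} and Brenton--Morrow \cite{BM} predicts that the boundary is singular unless the compactification is projective space. We prove this for algebraic varieties in every characteristic:

\begin{theorem}\label{thm:main}
Let $k$ be an algebraically closed field. Let $X$ be a smooth complete variety of dimension $n\geq1$ over $k$, and let $Y\subset X$ be a smooth connected divisor. If
\[
X\setminus Y\ \cong\ \A^n_k,
\]
then $X\cong\PP^n_k$ and $Y$ is a hyperplane.
\end{theorem}

For K\"ahler compactifications of $\C^n$, the conjecture was proved for $n\leq6$ by Van de Ven and Fujita \cite{VdV,Fuj}. Li--Zhou \cite{LZ} proved it in all dimensions by means of equivariant symplectic homology, and Wang \cite{Wang} extended their method to complements of smooth hypersurfaces. A Hodge-theoretic proof for $n\not\equiv3\pmod4$ is due to Li--Peternell \cite{LP}. These arguments are not available in positive characteristic, where a compactification is not known in advance to lift to characteristic zero. To our knowledge, Theorem~\ref{thm:main} was open there outside low dimensions.

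Our method also applies to a singular boundary. Whenever $Y$ is a prime divisor with complement $\A^n$, it is the ample generator of $\Pic(X)$. The \emph{index} of $X$ is the integer $r$ with $-K_X\sim rY$.

\begin{theorem}\label{thm:sing}
Let $X$ be a smooth complete variety of dimension $n$ over an algebraically closed field, and let $Y\subset X$ be a prime divisor with $X\setminus Y\cong\A^n$. If $Y$ is singular and $r$ is the index of $X$, then
\[
\dim\Sing Y\ \geq\ \min\Bigl\{\,n-r,\ \ r-\frac n2-1\Bigr\}.
\]
\end{theorem}

\begin{corollary}\label{cor:quadric}
In Theorem~\ref{thm:sing}, suppose that the field is $\C$, that $n\geq3$, and that the singularities of $Y$ are isolated. If $r>\frac n2+1$, then $X$ is a quadric and $Y$ is a tangent hyperplane section.
\end{corollary}

These two statements appear to be new over $\C$ as well. There, projective compactifications with irreducible boundary have been classified in dimension three (see \cite{Fur}), and in dimension four for index three \cite{Pro}. The latter classification includes a boundary with an isolated singularity in the quintic del Pezzo fourfold, so the strict inequality in Corollary~\ref{cor:quadric} is necessary.

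Our proof needs the identification of $X\setminus Y$ with $\A^n$ to be algebraic, whereas \cite{LZ} allows a biholomorphism. It does not address Fujita's stronger conjecture, in which the complement is only assumed to be acyclic \cite{Fuj,LP}.

\subsection{Outline of the argument}

By a theorem of Kachi--Koll\'ar, Theorem~\ref{thm:main} reduces to the equality $r=n+1$. A vector of Laurent series $a\in k((t))^n$ extends to an arc in $X$, which meets $Y$ to some order $q(a)$. This gives a filtration
\[
k[[t]]^n=B_0\subset B_1\subset B_2\subset\cdots,\qquad B_d=\{a:q(a)\leq d\}.
\]
Each $B_d$ becomes an algebraic set after truncation. We show that $B_q\setminus B_{q-1}$ has the same compactly supported cohomology as the space of jets in $X$ with contact order $q$ along $Y$, up to a shift that involves $2qr$.

On the other hand, there are linear spaces of arbitrarily large dimension between $B_1$ and the later terms of the filtration. Every cohomology class of $B_1\setminus B_0$ must therefore cancel against a class of another stratum. If $Y$ is smooth, the class of lowest degree can cancel only against $B_0$, and comparing degrees gives $r=n+1$. If $Y$ is singular, it may also cancel against jets based at singular points. Estimating their degrees gives Theorem~\ref{thm:sing}.

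The recovery of the index from a lowest degree is the algebraic counterpart of an argument with symplectic homology in \cite{LZ} and \cite[Lemma~5.1]{Wang}. Formal loop spaces were studied by Kapranov--Vasserot \cite{KV}. The analogy between contact loci and Floer theory is developed in \cite{BFLN}, and a loop cohomology for smooth affine varieties in \cite{Bud}. Our comparison of strata is a cohomological form of the change of variables formula of Kontsevich and Denef--Loeser \cite{DL}; see \cite{CMI} for a derived version of that formula. We prove the statements we need directly, using only schemes of finite type.

Section~\ref{sec:algebra} treats the boundary divisor and the reduction to the index. Section~\ref{sec:loops} constructs the filtration and relates its strata to jets. Section~\ref{sec:model} compares their cohomology and proves the cancellation statement. Section~\ref{sec:index} contains the degree estimates, from which the theorems are deduced in Section~\ref{sec:finish}.

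\subsection{Conventions}

Throughout, $k$ is algebraically closed, $X$ is a smooth complete variety of dimension $n\geq1$, and $Y$ is a prime divisor whose complement $U$ is identified with $\Spec k[x_1,\dots,x_n]$. We put
\[
\Sigma=\Sing Y,\qquad Y^\circ=Y\setminus\Sigma,\qquad s=\dim\Sigma,
\]
with $s=-1$ if $\Sigma$ is empty. Points are $k$-points unless stated otherwise, and locally closed subsets carry their reduced structure. An \emph{affine bundle} is a Zariski locally trivial fibration with an affine space as fiber.

Cohomology is \'etale cohomology with coefficients in $\Lambda=\Z/\ell$, for a prime $\ell$ invertible in $k$ that will be fixed in Section~\ref{sec:algebra}. Tate twists are omitted. We use proper base change, Poincar\'e duality, and Artin's theorem that the cohomology of an affine variety vanishes above its dimension \cite{SGA4}. An affine bundle induces an isomorphism on ordinary cohomology.

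We will also use the following consequence of these results. Let $f:V\to W$ be a smooth morphism of pure relative dimension $\delta$ between separated $k$-schemes of finite type. Suppose that each closed fiber has the cohomology of a point. By base change and duality, the trace map $Rf_!\Lambda\to\Lambda[-2\delta]$ is an isomorphism at every closed point, hence everywhere by constructibility. Thus
\begin{equation}\label{eq:shift}
H^j_c(V)\cong H^{j-2\delta}_c(W).
\end{equation}

\section{The boundary divisor and the reduction to the index}\label{sec:algebra}

The form $\omega=\dd x_1\wedge\dots\wedge\dd x_n$ has neither zeros nor poles on $U$. There is therefore an integer $r$ such that
\begin{equation}\label{eq:r}
\operatorname{div}\omega=-rY.
\end{equation}
We first check that $r$ is the index, and explain why it suffices to determine it.

\begin{lemma}\label{lem:ample}
The group $\Pic(X)$ is freely generated by $\mathcal O_X(Y)$, and this line bundle is ample. In particular, $X$ is projective.
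\end{lemma}

\begin{proof}
Since $\Pic(U)=0$, the class of $Y$ generates $\Pic(X)$. It has infinite order, because a nonzero effective divisor on a complete variety is never principal.

Let $V\subset X$ be a nonempty affine open subset. Its complement is nonempty and of pure codimension one, so it is an effective divisor linearly equivalent to some $mY$. The observation just made shows that $m>0$. Hence $X$ is covered by affine open sets that are nonvanishing loci of sections of positive powers of $\mathcal O_X(Y)$. This proves ampleness.
\end{proof}

\begin{lemma}\label{lem:KK}
If $r=n+1$, then $X\cong\PP^n$ and $Y$ is a hyperplane.
\end{lemma}

\begin{proof}
We use the following theorem of Kachi--Koll\'ar \cite{KK}, valid over an algebraically closed field of any characteristic: a smooth projective $n$-fold whose anticanonical divisor is $n+1$ times an ample divisor is isomorphic to $\PP^n$. It applies by \eqref{eq:r} and Lemma~\ref{lem:ample}. The divisor $Y$ generates $\Pic(X)$, so it is a hyperplane.
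\end{proof}

From now on, $\ell$ is a prime invertible in $k$ that does not divide the positive integer $(Y^n)$. Let $P\to Y^\circ$ be the normal bundle of $Y^\circ$ in $X$ with its zero section removed. The only global information we need about the boundary is the lowest degree in which $P$ has compactly supported cohomology.

\begin{lemma}\label{lem:b}
There is an integer $b$ with $0\leq b\leq2s+2$ such that
\[
H^j_c(P)=0\quad\text{for }j\leq b,\qquad H^{b+1}_c(P)\neq0.
\]
In particular, $b=0$ when $Y$ is smooth.
\end{lemma}

\begin{proof}
Let $h=c_1(\mathcal O_X(Y))\in H^2(X)$. Our choice of $\ell$ gives $h^n\neq0$. Since $Y$ is reduced, $s+1\leq n-1$, and so $h^{s+1}\neq0$. The groups $H^j_c(U)$ vanish for $j<2n$, so restriction from $X$ to $Y$ is injective in those degrees. Thus $h^{s+1}|_Y\neq0$. The exact sequence
\[
H^{2s+2}_c(Y^\circ)\longrightarrow H^{2s+2}(Y)\longrightarrow H^{2s+2}(\Sigma)=0
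\]
shows that $H^{2s+2}_c(Y^\circ)\neq0$. Define $b$ to be the least integer with $H^b_c(Y^\circ)\neq0$.

For the $\mathbb G_m$-torsor $\pi:P\to Y^\circ$, the sheaf $R^j\pi_!\Lambda$ is the constant sheaf $\Lambda$ for $j=1,2$ and vanishes otherwise. The Leray spectral sequence gives $H^j_c(P)=0$ for $j\leq b$ and $H^{b+1}_c(P)\cong H^b_c(Y^\circ)$.
\end{proof}

\section{Formal loops and contact loci}\label{sec:loops}

Put $O=k[[t]]$ and $K=k((t))$, with valuation $\ord$. A point of $U(K)=K^n$ can be truncated in two ways: as a vector of Laurent series, or as an arc in $X$. We construct the two resulting families of algebraic sets, and morphisms between them.

\subsection{The filtration by contact order}

Since $X$ is complete, each $a\in K^n$ extends uniquely to an arc $\gamma_a:\Spec O\to X$. Let $q(a)\geq0$ be the order of a local equation of $Y$ along $\gamma_a$, and set
\[
B_d=\{a\in K^n:q(a)\leq d\},\qquad S_q=\{a\in K^n:q(a)=q\}.
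\]

To obtain equations for these sets, choose $e\geq1$ such that $eY$ is very ample and the subspace $H^0(X,\mathcal O_X(eY))\subset k[x_1,\dots,x_n]$ contains all the $x_i$. Take a basis $F_0,\dots,F_\nu$ of this subspace with $F_0=1$ and $F_i=x_i$ for $1\leq i\leq n$. Let $D$ be the largest degree of the polynomials $F_j$. The basis embeds $X$ in $\PP^\nu$, with homogeneous coordinates $z_0,\dots,z_\nu$, and $z_0$ cuts out the divisor $eY$.

Represent $\gamma_a$ by homogeneous coordinates in $O$, one of which is a unit. Then $z_0$ has order $e\,q(a)$, and $z_j/z_0=F_j(a)$. It follows that, for $a\in S_q$,
\begin{equation}\label{eq:arc}
\min_j\ord F_j(a)=-eq,\qquad
\gamma_a=[\,t^{eq}F_0(a):\dots:t^{eq}F_\nu(a)\,].
\end{equation}
In particular, for all integers $d,M\geq0$,
\begin{equation}\label{eq:sandwich}
B_0=O^n,\qquad B_d\subset t^{-ed}O^n,\qquad t^{-M}O^n\subset B_{DM}.
\end{equation}

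If $a\in t^{-ed}O^n$ and $c\in t^NO^n$ with $N\geq0$, expanding the polynomials gives
\begin{equation}\label{eq:taylor}
\ord\bigl(F_j(a+c)-F_j(a)\bigr)\geq N-Ded.
\end{equation}
Suppose that $N>Ded$. By \eqref{eq:arc} and \eqref{eq:taylor}, the sets $S_q$ with $q\leq d$ are stable under translation by $t^NO^n$. We denote the quotients of $B_d$ and $S_q$ by $B_{d,N}$ and $S_{q,N}$.

For $M\geq ed$, these quotients lie in the affine space
\[
V_{M,N}=(t^{-M}O/t^NO)^n\cong\A^{n(M+N)}.
\]
We represent its points by vectors of Laurent polynomials with exponents in $[-M,N)$. The subset $B_{d,N}$ is closed: it is defined by the vanishing of the coefficients of $t^i$ in $F_j(a)$, for all $j$ and all $i<-ed$. Its structure does not depend on $M$, since $V_{M,N}$ is a linear subspace of $V_{M+1,N}$. For $q\geq1$, the stratum
\[
S_{q,N}=B_{q,N}\setminus B_{q-1,N}
\]
is open in $B_{q,N}$. For $N'\geq N$, the truncation $S_{q,N'}\to S_{q,N}$ is a trivial affine bundle with fiber $\A^{n(N'-N)}$.

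\subsection{Comparison of the truncations}

Let $J_m(X)$ be the scheme of $m$-jets $\Spec k[t]/(t^{m+1})\to X$. For $m\geq q\geq1$, the \emph{contact locus}
\[
C_{q,m}\subset J_m(X)
\]
is the locally closed subset of jets along which a local equation of $Y$ has order exactly $q$. We abbreviate $C_{q,q}$ to $C_q$. Since $X$ is smooth, the truncation $C_{q,m'}\to C_{q,m}$ is an affine bundle with fiber $\A^{n(m'-m)}$ for $m'\geq m$. For the same reason, every point of $C_{q,m}$ is the $m$-jet of $\gamma_a$ for some $a\in S_q$.

\begin{lemma}\label{lem:maps}
Fix $q\geq1$.
\begin{enumerate}
\item If $N>Deq$ and $m\geq N+2eq$, there is a morphism $f:C_{q,m}\to S_{q,N}$ that sends the $m$-jet of $\gamma_a$ to the class of $a$, for every $a\in S_q$.
\item If $m\geq q$ and $N>Deq+m$, there is a morphism $g:S_{q,N}\to C_{q,m}$ that sends the class of $a$ to the $m$-jet of $\gamma_a$, for every $a\in S_q$.
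\end{enumerate}
\end{lemma}

\begin{proof}
The sources are reduced and the targets are separated. It therefore suffices to construct the maps locally, as morphisms to $V_{eq,N}$ and $J_m(X)$, with the stated effect on points.

For the first map, let $\Spec A\subset C_{q,m}$ be an affine open set on which some fixed coordinate $z_j$ does not vanish at the base point of the jet. The universal jet gives elements $w_i=z_i/z_j$ of $A[t]/(t^{m+1})$. At every point, $w_0$ has order $eq$. Since $A$ is reduced, $w_0=t^{eq}u$ for a unit $u$ that is well defined modulo $t^{m+1-eq}$. The expressions
\[
t^{-eq}\,w_i\,u^{-1},\qquad1\leq i\leq n,
\]
are then well defined modulo $t^{m+1-2eq}$, and hence modulo $t^N$. Their coefficients define $f$.

For the second map, let $\Spec A\subset S_{q,N}$ be an affine open set, and let $\mathbf a\in A[t,t^{-1}]^n$ be the universal vector of Laurent polynomials. By \eqref{eq:arc} and the reducedness of $A$, the elements $t^{eq}F_j(\mathbf a)$ lie in $A[t]$, and their constant terms generate the unit ideal. They define a morphism
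\begin{equation}\label{eq:Gamma}
\Gamma:\Spec A[[t]]\longrightarrow\PP^\nu.
\end{equation}
It factors through $X$, because the homogeneous equations of $X$ vanish identically on $(F_0,\dots,F_\nu)$. After inverting $t$ it is the point $\mathbf a$ of $U$. Let $g$ be its $m$-jet. By \eqref{eq:arc} and \eqref{eq:taylor}, changing $a$ by an element of $t^NO^n$ does not change the $m$-jet of $\gamma_a$. Thus $g$ has the stated effect for every representative.
\end{proof}

\section{The filtration and its contact-locus model}\label{sec:model}

We now compute the cohomology of the strata $S_{q,N}$ in terms of the pair $(X,Y)$. For $q\geq1$ and $i\in\Z$, define
\begin{equation}\label{eq:G}
G^i_q=H_c^{\,i+2n(q+1)-2qr}(C_q).
\end{equation}

\subsection{Change of variables}

The index enters through the next proposition. It measures the difference between two lattices of tangent vectors along an arc, one coming from $X$ and one from the coordinates on $U$.

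\begin{proposition}\label{prop:change}
For $q\geq1$ and $N>Deq$, one has
\[
H_c^{\,i+2nN}(S_{q,N})\cong G^i_q,\qquad
\dim S_{q,N}-nN=\dim C_q-n(q+1)+qr.
\]
\end{proposition}

\begin{proof}
Choose $m$, then $N'$, then $m'$ large enough for Lemma~\ref{lem:maps} to give morphisms
\[
C_{q,m'}\xrightarrow{\ f'\ }S_{q,N'}\xrightarrow{\ g\ }C_{q,m}\xrightarrow{\ f\ }S_{q,N}.
\]
The composites $gf'$ and $fg$ agree on points with the truncation maps. They are therefore equal to those maps, and are affine bundles. In particular, $f$ is surjective. We will show that $f$ is smooth, and that its closed fibers have the cohomology of a point and dimension
\begin{equation}\label{eq:delta}
\delta=n(m+1)-qr-nN.
\end{equation}

For smoothness we use the infinitesimal criterion. Let $A\to A_0$ be a surjection of local Artinian $k$-algebras with residue field $k$. Let $\alpha\in C_{q,m}(A_0)$ and $\beta\in S_{q,N}(A)$ have the same image in $S_{q,N}(A_0)$. Since $gf'$ is an affine bundle, $\alpha$ lifts to some $\alpha'\in C_{q,m'}(A_0)$. Since $fg$ is smooth, $f'(\alpha')$ extends to a point $\beta'\in S_{q,N'}(A)$ over $\beta$. Then $g(\beta')$ extends $\alpha$ and lies over $\beta$. Hence $f$ is smooth.

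Fix a point of $S_{q,N}$, and let $a$ be its Laurent polynomial representative. Taking scheme-theoretic fibers over this point gives
\begin{equation}\label{eq:fibers}
Z'\xrightarrow{\ f'\ }E\xrightarrow{\ g\ }Z.
\end{equation}
Here $Z$ is the fiber of $f$, the scheme $E$ is an affine space, and the composite is an affine bundle. It follows that $H^*(Z)\to H^*(E)$ is injective. Thus $Z$ is connected and has the cohomology of a point.

It remains to compute $\dim Z$. Let $L$ be the $O$-module of sections of $\gamma_a^*T_X$. The basis $\partial/\partial x_1,\dots,\partial/\partial x_n$ identifies $L$ with a lattice in $K^n$. By \eqref{eq:r}, the determinant of an $O$-basis of $L$ has order $-qr$. The tangent space of $J_m(X)$ at the jet of $\gamma_a$ is $L/t^{m+1}L$.

Increasing $m$ by one increases both $\dim Z$ and $\delta$ by $n$. To prove that they are equal, we may therefore enlarge $m$, and then $N'$ and $m'$, so that
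\begin{equation}\label{eq:lattices}
t^{N'}O^n\subset t^{m+1}L\subset t^NO^n.
\end{equation}
A tangent vector to $E$ at $a$ is a point $a+\varepsilon c$ over $k[\varepsilon]/(\varepsilon^2)$, where $c$ is a vector of polynomials with exponents in $[N,N')$. Evaluating \eqref{eq:Gamma} at this point gives a first-order deformation of $\gamma_a$ in $X$, that is, an element of $L$. After inverting $t$ the deformation is $a+\varepsilon c$, so this element is $c$. Consequently $c\in L$, and
\[
\dd g(c)=c\bmod t^{m+1}L.
\]
By \eqref{eq:lattices}, the image of $T_aE$ under $\dd g$ is $t^NO^n/t^{m+1}L$. This image is the whole tangent space of $Z$, because the composite \eqref{eq:fibers} is smooth and $f'$ sends the $m'$-jet of $\gamma_a$ to $a$. Comparing the determinants of the two lattices now gives
\[
\dim Z=\dim_k\bigl(t^NO^n/t^{m+1}L\bigr)=\bigl(n(m+1)-qr\bigr)-nN,
\]
which proves \eqref{eq:delta}.

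Finally, apply \eqref{eq:shift} to $f$ and to the affine bundle $C_{q,m}\to C_q$. We obtain
\[
H_c^{\,i+2nN}(S_{q,N})\cong H_c^{\,i+2n(m+1)-2qr}(C_{q,m})\cong H_c^{\,i+2n(q+1)-2qr}(C_q).
\]
The same two morphisms give $\dim S_{q,N}+\delta=\dim C_q+n(m-q)$, which is the second assertion.
\end{proof}

\subsection{Cancellation}

The linear structure of $U$ now imposes a relation between the contact loci of different orders.

\begin{proposition}\label{prop:cancel}
The following hold.
\begin{enumerate}
\item There is an integer $q\geq1$ with $\dim C_q>n(q+1)-qr$.
\item If $G^i_1\neq0$ and $i\neq1$, then $G^{i+1}_q\neq0$ for some $q\geq2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Given $i$, choose $M\geq e$ with $2nM\neq i$. Put $d=DM$ and fix $N>Ded$. By \eqref{eq:sandwich}, there are closed embeddings
\begin{equation}\label{eq:factor}
B_{1,N}\subset V_{M,N}\subset B_{d,N}.
\end{equation}
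The stratum $B_{0,N}$ is $\A^{nN}$, whereas $\dim V_{M,N}>nN$. Hence $\dim S_{q,N}>nN$ for some $q$ with $1\leq q\leq d$. The first assertion follows from Proposition~\ref{prop:change}.

For the second, write $j=i+2nN$. The compactly supported cohomology of $V_{M,N}$ is concentrated in degree $2n(M+N)\neq j$. By \eqref{eq:factor}, the restriction map
\begin{equation}\label{eq:zero}
H^j_c(B_{d,N})\longrightarrow H^j_c(B_{1,N})
\end{equation}
is zero. For $1\leq q\leq d$, the open stratum $S_{q,N}\subset B_{q,N}$ and Proposition~\ref{prop:change} give an exact sequence
\[
H^{j-1}_c(B_{q-1,N})\longrightarrow G^i_q\longrightarrow H^j_c(B_{q,N})\longrightarrow H^j_c(B_{q-1,N})\longrightarrow G^{i+1}_q.
\]
Since $i\neq1$, we have $H^{j-1}_c(B_{0,N})=0$. Thus $G^i_1$ injects into $H^j_c(B_{1,N})$, which is therefore nonzero. If $G^{i+1}_q$ vanished for all $q\geq2$, the restriction maps with $2\leq q\leq d$ would all be surjective. Their composite is \eqref{eq:zero}, a contradiction.
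\end{proof}

\section{Recovering the index}\label{sec:index}

To apply Proposition~\ref{prop:cancel}, we need lower bounds for the degrees occurring in $G_q$. Divide $C_q$ into the open subset $C_q^\circ$ of jets based on $Y^\circ$ and the closed subset $C_q^\Sigma$ of jets based on $\Sigma$.

\subsection{Jets at smooth points of the boundary}

\begin{lemma}\label{lem:smooth}
For $q\geq1$ there is an affine bundle $C_q^\circ\to P$ with fiber $\A^{(n-1)q}$. Consequently
\[
\dim C_q^\circ=n(q+1)-q,\qquad
H_c^{\,i+2n(q+1)-2qr}(C_q^\circ)\cong H_c^{\,i+2n-2q(r-1)}(P).
\]
\end{lemma}

\begin{proof}
A jet in $C_q^\circ$ assigns to each local section of the ideal of $Y$ the coefficient of $t^q$ in its pullback. This is a nonzero functional on the conormal line at the base point of the jet, and so defines a point of $P$.

Near a point of $Y^\circ$, choose \'etale coordinates $y_1,\dots,y_n$ on $X$ with $Y=\{y_1=0\}$. A $q$-jet is determined by its base point and by the coefficients of $t,\dots,t^q$ in the $y_i$, which can be prescribed freely. It lies in $C_q^\circ$ exactly when $y_1=ct^q$ with $c\neq0$. The map to $P$ records the base point and $c$, and forgets the $(n-1)q$ coefficients of $y_2,\dots,y_n$. It is thus an affine bundle, and the formulas follow from $\dim P=n$ and \eqref{eq:shift}.
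\end{proof}

\subsection{Jets at singular points of the boundary}

No description of the singularities is required here. It is enough to count the equations of the contact locus.

\begin{lemma}\label{lem:Artin}
Let $W$ be a smooth affine variety of dimension $w$, and let $Z\subset W$ be the common zero set of $c\geq0$ regular functions. Then $H^j_c(Z)=0$ for $j<w-c$.
\end{lemma}

\begin{proof}
Artin vanishing and duality give $H^j_c(W)=0$ for $j<w$. The smooth open set $W\setminus Z$ is covered by $c$ affine open sets with affine intersections. Its ordinary cohomology therefore vanishes above degree $w+c-1$, and by duality $H^j_c(W\setminus Z)=0$ for $j\leq w-c$. Now use the exact sequence $H^j_c(W)\to H^j_c(Z)\to H^{j+1}_c(W\setminus Z)$.
\end{proof}

\begin{lemma}\label{lem:singular}
The set $C_1^\Sigma$ is empty. For $q\geq2$,
\[
H^j_c(C_q^\Sigma)=0\qquad\text{whenever }j<n(q+1)-q+2.
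\]
\end{lemma}

\begin{proof}
Fix $x\in\Sigma$. In formal coordinates $y_1,\dots,y_n$ at $x$, an equation $\varphi$ of $Y$ has no terms of degree less than two. A $q$-jet based at $x$ has the form $y(t)=v_1t+\dots+v_qt^q$ with $v_i\in k^n$, and
\[
\varphi(y(t))\equiv\varphi_2t^2+\dots+\varphi_qt^q\pmod{t^{q+1}},
\]
where $\varphi_i$ is a polynomial in $v_1,\dots,v_{i-1}$. In particular, contact order one does not occur.

For $q\geq2$, the fiber of $\pi:C_q^\Sigma\to\Sigma$ over $x$ has underlying reduced scheme $Z\times\A^n$. The last factor is the free vector $v_q$, and
\[
Z=\{\varphi_2=\dots=\varphi_{q-1}=0\}\ \subset\ W=\{\varphi_q\neq0\}\ \subset\ \A^{n(q-1)}.
\]
The set $W$ is empty or is a smooth affine variety, and $Z$ is cut out by $q-2$ equations. By Lemma~\ref{lem:Artin}, the compactly supported cohomology of the fiber vanishes below degree
\[
n(q-1)-(q-2)+2n=n(q+1)-q+2.
\]
By base change, the constructible sheaves $R^j\pi_!\Lambda$ vanish in the same range. The Leray spectral sequence finishes the proof.
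\end{proof}

\subsection{The lowest class of the first stratum}

\begin{proposition}\label{prop:alternative}
Suppose $r\geq2$, and let $b$ be the integer of Lemma~\ref{lem:b}. Then either
\begin{equation}\label{eq:first}
b=2(n+1-r),
\end{equation}
or $Y$ is singular and there is an integer $q\geq2$ with
\begin{equation}\label{eq:second}
b+2r-2n\ \geq\ q(2r-n-1)-n+2.
\end{equation}
\end{proposition}

\begin{proof}
Put $i=b+2r-2n-1$. Since $C_1=C_1^\circ$, Lemmas~\ref{lem:smooth} and~\ref{lem:b} give
\[
G^i_1\cong H_c^{b+1}(P)\neq0.
\]
The equality $i=1$ is equivalent to \eqref{eq:first}. Suppose that it fails. Proposition~\ref{prop:cancel} then supplies $q\geq2$ such that
\[
H^j_c(C_q)\neq0,\qquad j=i+1+2n(q+1)-2qr.
\]
The open subset $C_q^\circ$ does not contribute in this degree. Indeed, $(q-1)(r-1)\geq1$, so the same two lemmas give
\[
H^j_c(C_q^\circ)\cong H_c^{\,b+2-2(q-1)(r-1)}(P)=0.
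\]
Hence $H^j_c(C_q)$ injects into $H^j_c(C_q^\Sigma)$. It follows that $\Sigma$ is nonempty, and Lemma~\ref{lem:singular} gives $j\geq n(q+1)-q+2$. Substituting the value of $j$ yields \eqref{eq:second}.
\end{proof}

\section{Proof of the main theorems}\label{sec:finish}

\subsection{Smooth boundary}

Suppose that $Y$ is smooth. Then $C_q=C_q^\circ$ has dimension $n(q+1)-q$ for every $q\geq1$, so the first part of Proposition~\ref{prop:cancel} gives $r\geq2$. Only the first alternative in Proposition~\ref{prop:alternative} is possible. Since $b=0$, it reads $r=n+1$. Theorem~\ref{thm:main} now follows from Lemma~\ref{lem:KK}.\hfill$\square$

\subsection{Singular boundary}

Suppose that $Y$ is singular, so that $s\geq0$. If $r\leq\frac n2+1$, the inequality in Theorem~\ref{thm:sing} is automatic. Otherwise $r\geq2$ and $2r-n-1>0$, and we apply Proposition~\ref{prop:alternative} together with the bound $b\leq2s+2$.

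If \eqref{eq:first} holds, then $s\geq n-r$. If \eqref{eq:second} holds, its right side is at least its value at $q=2$. Thus
\[
2s+2+2r-2n\ \geq\ 4r-3n,
\]
that is, $s\geq r-\frac n2-1$. This proves Theorem~\ref{thm:sing}.\hfill$\square$

\subsection{Isolated singularities}

Under the hypotheses of Corollary~\ref{cor:quadric}, we have $s=0<r-\frac n2-1$. Theorem~\ref{thm:sing} therefore gives $r\geq n$. By Kobayashi--Ochiai \cite{KO}, a complex projective $n$-fold whose anticanonical divisor is $r$ times an ample divisor is $\PP^n$ if $r\geq n+1$, and is a quadric if $r=n$. In either case $Y$ is a hyperplane section, since it generates $\Pic(X)$ and $n\geq3$. As $Y$ is singular, $X$ is a quadric and the hyperplane is tangent to it.\hfill$\square$

\end{document}
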